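# Integral apartments and top-degree cohomology of SLₙ over every number ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller, Patzt, Wilson and Yasaki determined, assuming the generalized Riemann hypothesis (GRH), which Steinberg modules of number fields are generated by integral apartments. They also gave lower bounds for the top-degree rational cohomology of $\mathrm{SL}_n$ over three imaginary quadratic rings. We prove the classification without GRH and show that their lower bounds are equalities. More generally, we compute the top-degree rational cohomology of $\mathrm{SL}_n$ over every number ring and at every congruence level, in terms of ray class characters and cusp forms on $\mathrm{GL}_2$ and $\mathrm{GL}_3$.

## 1. Introduction

Let $K$ be a number field with ring of integers $\mathcal O$, class group $\mathrm{Cl}$, class number $h$, and $r$ archimedean places. Let $\mathcal T_n(K)$ be the Tits building and $\mathrm{St}_n=\tilde H_{n-2}(\mathcal T_n(K);\mathbb Z)$ the Steinberg module. It is generated by the apartment classes $[v_1,\dots,v_n]$ of bases of $K^n$. An apartment is *integral* if $\mathcal O^n=\bigoplus_i(Kv_i\cap\mathcal O^n)$.

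If $\Gamma\subset\mathrm{SL}_n(K)$ is arithmetic, with virtual cohomological dimension $\nu=\nu_n$, then Borel–Serre duality [BS] gives
$$H^{\nu}(\Gamma;\mathbb Q)\cong(\mathrm{St}_n\otimes\mathbb Q)_\Gamma .$$
Call $K$ *exceptional* if $K=\mathbb Q(\sqrt d)$ with $d\in\{-19,-43,-67,-163\}$.

### Previous results

**Generation.** Integral apartments generate $\mathrm{St}_n$ if $\mathcal O$ is Euclidean (Ash–Rudolph [AR]), or if $h=1$ and $K$ has a real place (Church–Farb–Putman [CFP]). For $n\ge2$ they do not generate if $h>1$ [CFP], or if $K$ is exceptional (Miller–Patzt–Wilson–Yasaki [MPWY]). The remaining fields are totally imaginary, of degree at least $4$, with $h=1$. In [MPWY] they are handled by Weinberger's theorem that GRH makes their rings of integers Euclidean.

**Top cohomology.** The group $H^\nu(\mathrm{SL}_n(\mathcal O);\mathbb Q)$ vanishes in the two positive cases above [LS, CFP]. Its dimension is always at least $(h-1)^{n-1}$ [CFP]. For even $n$ and $d=-43,-67,-163$ it is at least $1$, $2^{n/2}$, $6^{n/2}$ respectively [MPWY].

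**Congruence subgroups.** For principal congruence subgroups and arbitrary $n$, the top cohomology is known at prime levels $p\le5$ over $\mathbb Z$ [LS, MPP] and at certain small primes of Euclidean rings [Pa]. Lower bounds at other levels appear in [MPP, Sc1].

### New results

Say that an apartment *splits with ranks* $n_1,\dots,n_k$ if its vectors can be partitioned into bases of subspaces $E_j$ of dimension $n_j$ such that $\mathcal O^n=\bigoplus_j(E_j\cap\mathcal O^n)$. Integral apartments are those that split with ranks $1,\dots,1$.

**Theorem A.** *Let $n\ge2$.*

1. *Unconditionally, $\mathrm{St}_n$ is generated by integral apartments if and only if $h=1$ and $K$ is not exceptional.*
2. *If $K$ is exceptional, then $\mathrm{St}_n$ is not even generated by all apartments that split with at least two odd ranks.*

Part (1) removes GRH from the classification in [MPWY]. It does not assert that the rings concerned are Euclidean. Part (2) strengthens [MPWY, Theorem 1.1].

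For an ideal class $c$, represented by $\mathfrak c$, put $\mathcal O^n_c=\mathcal O^{n-1}\oplus\mathfrak c$ and $b_n(c)=\dim H^\nu(\mathrm{SL}(\mathcal O^n_c);\mathbb Q)$.

**Theorem B.** *Let $n\ge 2$.*

1. *If $r\ge2$, then $b_n(c)=(h-1)^{n-1}$.*
2. *Let $K$ be imaginary quadratic with $\mathcal O^\times=\{\pm1\}$. Put $g(c)=\dim H^2(\mathrm{GL}(\mathcal O^2_c);\mathbb Q)$, and define elements of $\mathbb Z[\mathrm{Cl}]$ by*
$$e=\sum_c[c],\qquad s_+=\sum_c(g(c)-h+1)[c],\qquad s_-=\sum_c(b_2(c)-g(c))[c].$$
*Then $b_n(c)$ is the coefficient of $[c]t^n$ in*
$$\Big(1-\frac{et}{1+t}-s_+t^2\Big)^{-1}+\big(1-s_-t^2\big)^{-1}.$$
3. *In particular, for $d=-19,-43,-67,-163$ and $s=0,1,2,6$ respectively,*
$$\dim H^{\nu}(\mathrm{SL}_n(\mathcal O);\mathbb Q)=\begin{cases}s^{n/2}&n\text{ even},\\0&n\text{ odd}.\end{cases}$$

The three fields not covered, $\mathbb Q$, $\mathbb Q(i)$ and $\mathbb Q(\sqrt{-3})$, have Euclidean rings of integers, so $b_n=0$ for them.

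Theorem B follows from a result at arbitrary level. Fix a nonzero ideal $\mathfrak N$ divisible by an integer $\geq3$. Put
$$R=\mathcal O/\mathfrak N,\qquad G_n=\mathrm{GL}_n(R),\qquad U_n=\ker(\mathrm{GL}_n(\hat{\mathcal O})\to G_n).$$
Let $X_n$ be the space of tuples $(z_v)_{v\mid\infty}$ of positive definite symmetric or Hermitian forms on the spaces $K_v^n$, modulo simultaneous scaling. With $\mathbb A_f$ the finite adeles of $K$, put
$$Y_n=\mathrm{GL}_n(K)\backslash\big(X_n\times\mathrm{GL}_n(\mathbb A_f)/U_n\big),\qquad M_n=H^{n-1}_c(Y_n).$$
Cohomology has complex coefficients unless stated otherwise. The space $Y_n$ is a finite union of quotients $\Gamma_g\backslash X_n$ by neat groups. By [BS],
$$M_n=\mathrm{Hom}_{\mathrm{GL}_n(K)}\big(\mathrm{St}_n,\mathrm{Fun}(\mathrm{GL}_n(\mathbb A_f)/U_n)\big)=\bigoplus_g\mathrm{Hom}_{\Gamma_g}(\mathrm{St}_n,\mathbb C).\tag{1}$$
As $\mathfrak N$ varies, the $G_n$-modules $M_n$ determine the top rational cohomology of every congruence subgroup (see §6).

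We use the following notation.

- $V\boxtimes V'$ is parabolic induction from $G_a\times G_b$ to $G_{a+b}$.
- $\mathrm{St}_a(R)$ is the top reduced cohomology of the Tits complex of $R^a$ [Sc1], with $\mathrm{St}_1(R)=\mathbb C$.
- $\chi$ ranges over the characters of the ray class group $\mathrm{Cl}_{\mathfrak N}=K^\times\backslash\mathbb A_f^\times/U_1$. Each restricts to a character of $R^\times$.
- $S_n$ is the cuspidal cohomology $H^{n-1}_{\rm cusp}(Y_n)$ if $n=2$ and $r=1$, or if $n=3$ and $K=\mathbb Q$. Otherwise $S_n=0$.

**Theorem C.** *As a $G_n$-module, $M_n\cong\bigoplus V_1\boxtimes\cdots\boxtimes V_k$. The sum is over all words of total rank $n$ in the letters*
$$(\chi\circ\det)\otimes\mathrm{St}_a(R)\quad(\text{one for each pair }(\chi,a),\ a\ge1),\qquad S_2,\qquad S_3,$$
*in which no two adjacent letters carry the same $\chi$. In the Grothendieck ring with product $\boxtimes$,*
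$$1+\sum_{n\ge1}M_nt^n=\Big(1+\sum_{n\ge1}(-1)^nH^0(Y_n)t^n-S_2t^2-S_3t^3\Big)^{-1}.\tag{2}$$

**Corollary D.**

1. *If $r\ge2$ and $n\geq 2$, then $H^\nu(\Gamma;\mathbb Q)\cong\tilde H_{n-2}(\Gamma\backslash\mathcal T_n(K);\mathbb Q)$ for every congruence subgroup $\Gamma\subset\mathrm{SL}_n(\mathcal O)$.*
2. *Let $\Gamma_n(m)\subset\mathrm{SL}_n(\mathbb Z)$ be the principal congruence subgroup of level $m\ge3$. Put $\kappa=\varphi(m)/2$, $t_0=1/\kappa$, and $t_n=\dim H^{\binom n2}(\Gamma_n(m))$ for $n\geq1$. Then*
$$t_n=\kappa\sum_{j=1}^n\big((-1)^{j-1}+\sigma_j\big)\,|\mathrm{Gr}_j((\mathbb Z/m)^n)|\;t_{n-j}.$$
*Here $\mathrm{Gr}_j$ is the set of free rank $j$ summands, $\sigma_j=\dim H^{j-1}_{\rm cusp}(\Gamma_j(m))$ for $j=2,3$, and $\sigma_j=0$ otherwise.*

For $m=5$ the recursion gives $t_2,t_3,t_4=11,\ 621,\ 176331$, in agreement with [MPP].

**Sources of the methods.** The use of Vaserstein's theorem in this subject comes from [CFP]. The multiplicative structure on reductive Borel–Serre compactifications, and its relation to Steinberg homology, is due to Clausen and Jansen [CJ, Ja]. Franke's theory was used for low-degree estimates by Li–Sun [LiS]. Deng [De] recently used it in an announced proof of the Church–Farb–Putman vanishing conjecture for $\mathrm{SL}_n(\mathbb Z)$.

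Section 2 is independent of the rest of the paper.

## 2. Proof of Theorem A

Apartment classes are alternating and unchanged by rescaling a vector. They satisfy
$$\sum_i(-1)^i[v_0,\dots,\hat v_i,\dots,v_n]=0,$$
where dependent tuples count as zero [AR]. Concatenation defines products $\mathrm{St}(E)\otimes\mathrm{St}(E')\to\mathrm{St}(E\oplus E')$. In rank two, $[x,y]=(Ky)-(Kx)$.

### 2.1. Generation

The fields with $r=1$ and $h=1$ that are not exceptional have Euclidean rings of integers. By the results recalled in §1, it therefore suffices to prove generation when $h=1$ and $r\ge2$. Assume this.

Let $\mu$ be the number of roots of unity in $K$. For a nonzero ideal $I$ prime to $\mu$, including $I=\mathcal O$, one has $SK_1(\mathcal O,I)=0$ [BMS]. This gives two facts.

- **(V)** The group of matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathcal O)$ with $a-1,c,d-1\in I$ is generated by the elementary matrices $e_{12}(\mathcal O)$ and $e_{21}(I)$ (Vaserstein [Va]; see also Liehl [Li]).
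- **(E)** For $n\ge3$, the group generated by all $e_{ij}(I)$ contains the principal congruence subgroup $\mathrm{SL}_n(\mathcal O,I^2)$. Indeed, it contains the relative elementary group of level $I^2$ [Ti], which equals $\mathrm{SL}_n(\mathcal O,I^2)$ [BMS].

For $n=2$, consider the graph whose vertices are primitive vectors and whose edges are bases of $\mathcal O^2$. By (V), $\mathrm{SL}_2(\mathcal O)$ is generated by elements fixing an endpoint of the standard edge. It is also transitive on vertices. So the graph is connected, and integral apartments generate $\mathrm{St}_2$.

Now let $n\ge3$ and assume generation in smaller ranks. Let $Q$ be the quotient of $\mathrm{St}_n$ by the integral apartments. We show that $Q=0$.

**Step 1.** *For every nonzero $m\in\mathcal O$, the group $Q$ is generated by classes $[v_1,\dots,v_n]$ with $v_i\in\mathcal O^n$ whose determinant is a prime not dividing $m$.*

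Enlarge $m$ so that it is divisible by every prime of norm at most $n$. Inverting all elements prime to $m$ gives a semilocal principal ideal domain. Over such a ring, integral apartments generate [Sc1, Theorem B]. After clearing denominators, it suffices to treat $[v_1,\dots,v_n]$ with $v_i\in\mathcal O^n$ and determinant $D$ prime to $m$.

Let $\ell_i:\mathcal O^n\to\mathcal O$ be a surjective linear form vanishing on all $v_j$ with $j\ne i$. Since $\ell_i(v_i)$ divides $D$, the image of $(\ell_1,\dots,\ell_n)$ contains $D\mathcal O^n$.

A vector space over a field with more than $n$ elements is not a union of $n$ hyperplanes. So by the Chinese remainder theorem there is $w\in\mathcal O^n$ with every $\ell_i(w)$ prime to $D$. We can change the $\ell_i(w)$ independently by multiples of $D$. By Dirichlet's theorem for number fields, we may therefore arrange that each $\ell_i(w)$ is a prime not dividing $m$.

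Now
$$[v_1,\dots,v_n]=\sum_i\pm[w]\cdot[v_1,\dots,\hat v_i,\dots,v_n].$$
By induction, the second factor of the $i$th term is a sum of integral apartments of $\ker\ell_i$. The resulting apartments have determinant $\ell_i(w)$ up to a unit. This proves Step 1.

**Step 2: apartments of prime determinant.** Let $v_1,\dots,v_n\in\mathcal O^n$ have prime determinant $\pi\nmid\mu$, and put $\mathbb F=\mathcal O/\pi$. Modulo $\pi$ there is a nontrivial relation $\sum a_iv_i=0$, unique up to a scalar. Lifting the $a_i$ to $\mathcal O$, we have
$$\mathcal O^n=\sum_i\mathcal Ov_i+\mathcal O\,\pi^{-1}\sum_ia_iv_i.\tag{3}$$
If some $a_i$ is zero in $\mathbb F$, then (3) shows that the apartment splits with ranks $1,n-1$. By induction it is then zero in $Q$.

Suppose that all $a_i\ne0$. Put $V=\mathcal Ov_1+\mathcal Ov_2$ and $u=a_1v_1+a_2v_2\in V/\pi V$, and define
$$f:\mathrm{St}(V\otimes K)\to Q,\qquad f[x,y]=[x,y,v_3,\dots,v_n].$$
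Form a graph on the primitive vectors of $V$, whose edges are the bases of $V$ having a member that reduces into the line $\mathbb Fu$. For an edge $\{x,y\}$, the relation among $x,y,v_3,\dots,v_n$ has a zero coefficient, so $f[x,y]=0$. Hence $f[x,y]$ depends only on the components of $x$ and $y$.

Every vertex $y$ lies on an edge. To see this, complete $y$ to a basis $x,y$, and if $\bar y\notin\mathbb Fu$, add a suitable multiple of $y$ to $x$.

Let $\Gamma_u\subset\mathrm{SL}(V)$ be the stabilizer of $u$. It acts on the graph. If $\{x,y\}$ is an edge with $\bar x\in\mathbb Fu$, then in the basis $x,y$ the group $\Gamma_u$ is the group in (V) with $I=(\pi)$. So it is generated by elements fixing $x$ or $y$. Thus $\Gamma_u$ preserves every component, and
$$f\circ\gamma=f\qquad(\gamma\in\Gamma_u).\tag{4}$$

Normalize the determinant on $V$ by $\det(v_1,v_2)=1$. For $\alpha\in\mathbb F^\times$, the group $\Gamma_u$ is transitive on the primitive $y$ with $\det(u,y)=\alpha$. Indeed, each such $y$ belongs to a basis $x,y$ of determinant $1$ with $\bar x\in\mathbb Fu$, and then $u=\alpha\bar x$. Since also $f[x,y]=f[-x,y]$, there is a function $F:\mathbb F^\times\to Q$ such that
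$$f[x,y]=F(\alpha)-F(\beta)\quad\text{whenever }\det(x,y)=1,\ \ u=\alpha\bar x+\beta\bar y,\ \ \alpha\beta\ne0.\tag{5}$$
The same statements hold for any pair of positions in place of $(1,2)$.

**Step 3.** *The group $\mathrm{SL}_n(\mathcal O)$ acts trivially on $Q$.*

Take an apartment as in Step 2 with all $a_i\neq0$, and put $L=\sum\mathcal Ov_i$. For $c\in\mathcal O$, the transvection $v_j\mapsto v_j+c\pi v_i$ preserves $\mathcal O^n$ by (3). It fixes the class of the apartment in $Q$ by (4). By (E), this class is fixed by the level $\pi^2$ subgroup of $\mathrm{SL}(L)$. Since $\pi\mathcal O^n\subset L$, that subgroup contains $\mathrm{SL}_n(\mathcal O,\pi^3)$.

By Step 1, every element of $Q$ is therefore fixed by $\mathrm{SL}_n(\mathcal O,I)$ for some nonzero $I$ prime to any prescribed nonzero ideal. In particular it is fixed by two such groups with coprime levels $I$ and $J$. So it is fixed by all $e_{ij}(I+J)=e_{ij}(\mathcal O)$, and these generate $\mathrm{SL}_n(\mathcal O)$.

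**Step 4.** Fix a prime $\pi\nmid\mu$. Every $a\in(\mathbb F^\times)^n$ is the relation vector of a tuple of determinant $\pi$, because all lattices are free. By (3), two such tuples with the same $a$ differ by an element of $\mathrm{SL}_n(\mathcal O)$. By Step 3 they define the same element $\langle a\rangle\in Q$.

Fix $a_4,\dots,a_n$, and write $\langle\alpha,\beta,\gamma\rangle$ for this element as a function of the first three coordinates. By (5) in positions $(1,2)$, the difference
$$\langle\alpha,\beta,\gamma\rangle-\langle\alpha',\beta,\gamma\rangle$$
is independent of $\beta$. By (5) in positions $(2,3)$, both terms vanish when $\beta=\gamma$. So $\langle\alpha,\beta,\gamma\rangle$ is independent of $\alpha$. It vanishes when $\alpha=\beta$, again by (5), so it is always zero.

By Step 1, $Q=0$. This proves part (1). ∎

### 2.2. The exceptional fields

Let $K$ be exceptional. The quotient $Q_2$ of $\mathrm{St}_2$ by the integral apartments is the reduced $H_0$ of the graph of partial frames of $\mathcal O^2$. It is free abelian, and it is nonzero by a theorem of Cohn; see [MPWY, §2].

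Choose a flag of summands $0=V_0\subset\dots\subset V_l=\mathcal O^n$ whose quotients have rank $2$, except for a last quotient of rank $1$ if $n$ is odd. Keeping only the chambers that refine this flag defines Reeder's projection [Re]
$$\mathrm{St}_n\to\bigotimes_i\mathrm{St}((V_i/V_{i-1})\otimes K).$$
It kills apartments not containing the flag, and sends the others to $\pm$ the product of the induced apartments. It is surjective, so we obtain a surjection $\mathrm{St}_n\to Q_2^{\otimes\lfloor n/2\rfloor}\ne0$.

Suppose an apartment contains the flag and splits along subspaces $E_j$. Then $V_i=\bigoplus_j(V_i\cap E_j)$. If the two lines in a rank $2$ quotient come from different $E_j$, the induced apartment is integral. So the image of the apartment can be nonzero only if each such pair lies in a single $E_j$. In that case at most one $E_j$ has odd dimension. This proves part (2). ∎

## 3. Forms on the reductive Borel–Serre compactification

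A subset $T\subset\{1,\dots,n-1\}$ cuts $\{1,\dots,n\}$ into $k=|T|+1$ consecutive blocks, of sizes $n_1,\dots,n_k$. Let $P_T$ be the corresponding standard parabolic subgroup.

Let $\bar Y_n$ be the Borel–Serre compactification, a manifold with corners. The union $e_T$ of its open faces of type $T$ is a bundle of nilmanifolds over
$$Y_T=(Y_{n_1}\times\dots\times Y_{n_k})\times_{P_T(R)}G_n.$$
This description uses $\mathrm{GL}_n(\mathbb A_f)=P_T(\mathbb A_f)\mathrm{GL}_n(\hat{\mathcal O})$ and strong approximation for the unipotent radical.

Collapsing the fibres gives the reductive Borel–Serre compactification $\hat Y_n=\bigsqcup_TY_T$ [GHM]. The closure of $Y_T$ is
$$\hat Y_T=\bigsqcup_{T'\supset T}Y_{T'}=(\hat Y_{n_1}\times\dots\times\hat Y_{n_k})\times_{P_T(R)}G_n.$$
Put $C_n=H^*(\hat Y_n)$. Then $H^*(\hat Y_T)=C_{n_1}\boxtimes\dots\boxtimes C_{n_k}$.

Let $\mathcal E(\hat Y_n)$ be the algebra of smooth forms on $\bar Y_n$ whose restriction to each $e_T$ is pulled back from $Y_T$. Define $\mathcal E(\hat Y_T)$ in the same way. Restriction to faces gives maps $\mathcal E(\hat Y_T)\to\mathcal E(\hat Y_{T'})$ for $T\subset T'$.

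**Lemma 3.1.** *The complexes $\mathcal E(\hat Y_T)$ compute $H^*(\hat Y_T)$, compatibly with restriction.*

*Proof.* We treat $\hat Y_n$; products are handled identically. A point of $Y_T$ has a basis of neighbourhoods whose preimages in $\bar Y_n$ have the form
$$(\text{nilmanifold})\times(\text{ball})\times[0,\epsilon)^T.$$
Smooth functions of the last two factors belong to $\mathcal E$, so $\mathcal E$ is a complex of fine sheaves on $\hat Y_n$.

The contraction $(u,x,t)\mapsto(u,sx,st)$ preserves the closed faces and their fibrations. Its homotopy operator therefore preserves $\mathcal E$. At $s=0$ a form in $\mathcal E$ pulls back to a constant in degree $0$, and to zero in positive degrees. So $\mathcal E$ resolves the constant sheaf. ∎

Put $\omega_{v,j}=\mathrm{tr}((z_v^{-1}dz_v)^j)$. Let $W$ be the graded vector space spanned by the following formal symbols, where $\omega_{v,j}$ has degree $j$:

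- $\omega_{v,j}$ for $v$ complex and $j=3,5,7,\dots$;
- $\omega_{v,j}$ for $v$ real and $j=5,9,13,\dots$;
- $\sum c_v\omega_{v,1}$ with $\sum c_v=0$.

Let $\Lambda$ be the exterior algebra on $W$, with the coproduct for which $W$ is primitive.

Let $I_n$ be the algebra of forms on $X_n$ invariant under the identity component of $\mathrm{GL}_n(K\otimes\mathbb R)$. These forms are closed. The classical description of the cohomology of the compact dual [Bo1, §10] says that $I_n$ is generated by the image of $\Lambda$ and, for even $n$, one Euler form of degree $n$ at each real place. It also gives:
$$\Lambda^q\to I_n^q\ \text{ is bijective for }q\le n-1\text{ and injective for }q=n.\tag{6}$$

**Lemma 3.2.** *The forms coming from $\Lambda$ lie in $\mathcal E(\hat Y_n)$, and their restrictions to the $\hat Y_T$ are given by the iterated coproduct. The map $H^0(Y_n)\otimes\Lambda^q\to C_n^q$ is injective for $q\le n$.*

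*Proof.* On block diagonal matrices with blocks $(j,n-j)$, an element $\omega\in W$ restricts to $\omega\otimes1+1\otimes\omega$. An Euler form restricts to a product of Euler forms or to zero. Hence the restriction of any element of $I_n$ is pulled back from $X_j\times X_{n-j}$. In particular, its contraction with the vector field that rescales one block is zero.

Use horospherical coordinates $N\times A\times\prod X_{n_i}$ for $P_T$. The corner coordinates are $t_j=a^{-\alpha_j}$ for $j\in T$, where the $\alpha_j$ are the simple roots. An $NA$-invariant form is a sum of products of three kinds of factors:

- forms on $\prod X_{n_i}$;
- the forms $dt_j/t_j$;
- forms $t^\alpha\theta_\alpha$, where $\theta_\alpha$ is a left-invariant $1$-form on $N$ belonging to the root $\alpha$, and $t^\alpha=a^{-\alpha}$ is a nonconstant monomial in the $t_j$.

A term has a pole along $t_j=0$ only if it contains $dt_j/t_j$ and no root involving $\alpha_j$. The sum of these terms is detected by the contraction in the first paragraph, so it is zero. Thus the form is smooth on the corner. On the face $t=0$, only the terms coming from $\prod X_{n_i}$ survive. This proves the first assertion, and shows that all of $I_n$ extends in the same way.

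Suppose that a nonzero $\omega\in\Lambda^q$, with $q\le n$, equals $d\eta$ on some component, where $\eta\in\mathcal E$. Pass to a finite cover to which all of $I_n$ descends. The Hodge dual $*\bar\omega$ lies in $I_n$, so $\eta\wedge*\bar\omega$ lies in $\mathcal E$. It vanishes on the codimension one faces, because their fibres have positive dimension. Stokes' theorem gives $\int\omega\wedge*\bar\omega=0$, contradicting (6). ∎

Cuspidal cohomology injects into $H^*(Y_n)$ and lies in the image of $H_c^*(Y_n)$ [Bo2]. Choose compactly supported closed representatives for $S_n$. By averaging, we may do this linearly, $G_n$-equivariantly and component by component. Put
$$C'_n=(H^0(Y_n)\otimes\Lambda)\oplus S_n,$$
with $S_n$ in degree $n-1$. We have constructed a map from $C'_n$ to the closed forms in $\mathcal E(\hat Y_n)$, and hence a map $f_n:C'_n\to C_n$.

**Proposition 3.3.** *The map $f_n$ is bijective in degrees $\le n-1$ and injective in degree $n$.*

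Injectivity follows from Lemma 3.2, because $\Lambda^{n-1}=0$ whenever $S_n\ne0$. The case $n=1$ is then immediate. The next section proves the upper bound on $\dim C_n^q$ needed for $n\geq2$.

## 4. Low-degree cohomology

### 4.1. The results of Franke and Nair

Let $\mathbf G=\mathrm{Res}_{K/\mathbb Q}\mathrm{SL}_n$, with real Lie algebra $\mathfrak g$ and maximal compact subgroup $\mathsf K\subset\mathbf G(\mathbb R)$. Let $\Gamma$ be a neat congruence subgroup. Put $Y=\Gamma\backslash\mathbf G(\mathbb R)/\mathsf K$ and $\mathsf d=\dim Y$.

Let $\rho$ be the half-sum, with multiplicities, of the positive roots of the diagonal $\mathbb Q$-split torus. Put $\tau=(1-\epsilon)\rho$ for a small rational $\epsilon>0$. Consider Franke's weighted $L^2$ spaces of smooth functions on $\Gamma\backslash\mathbf G(\mathbb R)$,
$$\mathcal S^-=S_{\rho_\tau-\log},\qquad\mathcal S^+=S_{\rho_{-\tau}+\log}.$$
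Their weights on Siegel sets are $a^{\tau}$ and $a^{-\tau}$, up to logarithmic factors. In particular, $\mathcal S^-\subset L^2$.

Let $\mathcal A\subset\mathcal S^+$ be the space of automorphic forms with the generalized infinitesimal character of the trivial representation. Let $\mathcal A_2\subset\mathcal A$ be its square-integrable part. Then $H^*(\mathfrak g,\mathsf K;\mathcal A_2)$ is the space $\mathcal H^*$ of $L^2$ harmonic forms [BG]. We use three published results.

**(F1)** *There is an isomorphism $H^*(\hat Y)\cong H^*(\mathfrak g,\mathsf K;\mathcal S^-)$ compatible with the maps to $H^*(Y)$.*

This is a case of Nair's theorem [Na], which identifies weighted $L^2$ cohomology with the weighted cohomology of [GHM]. For our weight, the stalk of the weighted complex along the stratum of $P$ keeps those weights $-\beta$ of $H^*(\mathfrak n_P)$ for which each simple-root coefficient of $\beta$ is less than that of $\epsilon\rho$. These coefficients are nonnegative integers, so only $H^0(\mathfrak n_P)$ remains. The weighted complex is thus the constant sheaf.

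**(F2)** *Integration gives a perfect pairing between $H^q(\mathfrak g,\mathsf K;\mathcal S^-)$ and $H^{\mathsf d-q}(\mathfrak g,\mathsf K;\mathcal A)$.*

This combines Poincaré duality for opposite weights [Fr, GHM] with [Fr, Theorem 16]. The latter says that $\mathcal A\subset\mathcal S^+$ induces an isomorphism on cohomology, since $\tau$ is dominant.

**(F3)** [Fr, Theorem 14] *The module $\mathcal A/\mathcal A_2$ has a finite filtration whose quotients are direct summands of sums of normalized induced modules*
$$\mathrm{Ind}_{P(\mathbb R)}^{\mathbf G(\mathbb R)}\big(\sigma\otimes e^\lambda\otimes\mathrm{Sym}(\mathfrak a_{\mathbb C}^*)\big).\tag{7}$$
*Here $P$ is a proper standard rational parabolic with Langlands decomposition $P(\mathbb R)=MAN$, $\sigma$ is an irreducible unitary representation of $M$, and $\tau-\mathrm{Re}\,\lambda$ is a nonnegative combination of simple roots.*

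In particular, every simple-root coefficient of $\rho-\mathrm{Re}\,\lambda$ is strictly positive.

### 4.2. The degree estimate

**Proposition 4.1.** *For $q\le n-1$, harmonic projection $H^q(\hat Y)\to\mathcal H^q$ is injective.*

*Proof.* By (F1) and (F2), it suffices to show that $H^{\mathsf d-q}(\mathfrak g,\mathsf K;\mathcal A/\mathcal A_2)=0$. So suppose that a module (7) has cohomology in degree $\mathsf d-q$, where $P=P_T$ has $k\ge2$ blocks. We show that $q\ge n$.

By Shapiro's lemma and Kostant's theorem ([BW, III.3.3], [Fr, §7.4]), the degree $j$ cohomology of (7) is
$$\bigoplus_wH^{j-\ell(w)}(\mathfrak m,\mathsf K_M;\sigma\otimes F_w).$$
The sum is over Kostant representatives $w$ with $\lambda=-w\tilde\rho|_{\mathfrak a}$. Here $\tilde\rho$ is the half-sum of the absolute positive roots, and $F_w$ has highest weight $w\tilde\rho-\tilde\rho$.

Let $\mathsf d_M=\dim M/\mathsf K_M$, so that $\mathsf d=\mathsf d_M+\dim N+k-1$. Then for some $w$ and some $p\geq0$,
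$$q=p+\ell'+k-1,\qquad\ell'=\dim N-\ell(w),\qquad H^{\mathsf d_M-p}(\mathfrak m,\mathfrak k_M;\sigma\otimes F_w)\ne0.\tag{8}$$
Replace $\sigma$ by an irreducible constituent for $M^0$ that carries this cohomology. Call block $i$ *trivial* if $\mathrm{SL}_{n_i}(K\otimes\mathbb R)$ acts trivially on $\sigma$. Put $m_i=n_i$ for trivial blocks and $m_i=1$ for the others.

*Bound on $p$.* A nontrivial irreducible unitary representation of $\mathrm{SL}_a(\mathbb R)$ or $\mathrm{SL}_a(\mathbb C)$ has no cohomology in degree or codegree less than $a-1$, for any finite-dimensional coefficients [BW, V.3]. The Künneth formula gives
$$p\ge\sum_i(n_i-m_i).\tag{9}$$

*Bound on $\ell'$.* For each embedding $\iota:K\to\mathbb C$, the $\iota$-component of $w\tilde\rho$ is a permutation $(x_{\iota,1},\dots,x_{\iota,n})$ of $(\frac{n-1}2,\dots,\frac{1-n}2)$ that decreases within each block. Call $(\iota,a,b)$ a *crossing* if $a<b$ lie in different blocks and $x_{\iota,a}>x_{\iota,b}$. Then $\ell'$ is the number of crossings.

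Every block takes part in a crossing. Otherwise, for every $\iota$, the entries to its left are smaller than its entries, and those to its right are larger. Let $j\in T$ be a cut adjacent to this block. The first $j$ entries are then the $j$ smallest, for every $\iota$. So the coefficient of $\alpha_j$ in $\rho-\lambda$ is
$$\sum_\iota\sum_{a\le j}\Big(\frac{n+1}2-a+x_{\iota,a}\Big)=0,$$
contradicting (F3).

If block $i$ is trivial, Wigner's lemma forces $F_w$ to be trivial on that factor. The entries of the block are then consecutive for every $\iota$, so they all compare in the same way with any entry outside the block.

It follows that two blocks $i,j$ with one crossing between them have at least
$$m_im_j\ge1+(m_i-1)+(m_j-1)$$
crossings. Summing over such pairs, which involve every block, gives
$$\ell'\ge1+\sum_i(m_i-1).\tag{10}$$
Substituting (9) and (10) into (8) gives $q\ge n$. ∎

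### 4.3. End of the proof of Proposition 3.3

Let $q\le n-1$. We must show that $\dim C_n^q\le\dim C_n'^{\,q}$.

**The case $r\ge2$.** A nontrivial irreducible subrepresentation of $L^2(\Gamma\backslash\mathbf G(\mathbb R))$ is nontrivial at every archimedean place, because $\Gamma$ is an irreducible lattice. Its cohomology therefore vanishes below degree $r(n-1)$. So $\mathcal H^q$ consists of invariant forms.

For a component $\Gamma_g\backslash X_n$ of $Y_n$, put $\Gamma=\Gamma_g\cap\mathrm{SL}_n(K)$. The product of $\Gamma$ with the scalars in $\Gamma_g$ is normal of finite index in $\Gamma_g$. The compactified component is thus a quotient of $(S^1)^{r-1}\times\hat Y$ by a finite group. By Proposition 4.1 and (6), its $q$th Betti number is at most $\dim I_n^q=\dim\Lambda^q$.

**The case $r=1$.** Now $\Gamma_g\subset\mathrm{SL}_n(K)$ by neatness, so Proposition 4.1 applies to each component of $Y_n$.

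By Mœglin–Waldspurger [MW], each discrete automorphic representation $\Pi$ of $\mathrm{GL}_n$ is the Speh representation attached to a unitary cuspidal representation $\pi$ of $\mathrm{GL}_a$, where $n=ab$. Those with $a=1$ give the invariant forms, which by (6) contribute $H^0(Y_n)\otimes\Lambda^q$.

Let $a\ge2$, and suppose that $\Pi_\infty$ has cohomology. Then $\pi_\infty$ is generic and unitary, and the entries of its infinitesimal character are distinct with integral differences. This excludes complementary series, so $\pi_\infty$ is tempered.

In the classification of cohomological representations [Sp, VZ], $\Pi_\infty$ is then a module $A_{\mathfrak q}$ with the Levi subgroup shown below. Its lowest cohomological degree is half the difference between the dimensions of the symmetric spaces of $\mathrm{GL}_n$ and of that Levi subgroup.

| Case | Levi subgroup | Lowest degree | $(a,b)$ with lowest degree $\le n-1$ |
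|---|---|---|---|
| $K$ imaginary quadratic | $\mathrm{GL}_b(\mathbb C)^a$ | $n(n-b)/2$ | $(2,1)$ |
| $K=\mathbb Q$, $a$ even | $\mathrm{GL}_b(\mathbb C)^{a/2}$ | $n(n+1-b)/4$ | $(2,1)$, $(2,2)$ |
| $K=\mathbb Q$, $a$ odd | $\mathrm{GL}_b(\mathbb C)^{(a-1)/2}\times\mathrm{GL}_b(\mathbb R)$ | $(n+1)(n-b)/4$ | $(3,1)$ |

In each listed case the lowest degree is exactly $n-1$. The cases with $b=1$ contribute $S_n$.

It remains to treat $K=\mathbb Q$, $n=4$, $q=3$, where we must show that $H^3(\hat Y_4)=0$. The argument is an instance of the behaviour of residual classes studied by Rohlfs–Speh [RS].

Since $\Lambda^3=0$, all $L^2$ harmonic $3$-forms come from the case $(2,2)$. The infinitesimal character forces $\pi_\infty$ to be the discrete series of weight $3$. The constant term along $P_{\{2\}}$ embeds $\Pi$ in
$$J(\pi)=\mathrm{Ind}\big(\pi|\det|^{-1/2}\otimes\pi|\det|^{1/2}\big).$$

The $\mathrm{SO}(2)^2$-weights $(k_1,k_2)$ of $\pi_\infty\otimes\pi_\infty$ satisfy $|k_1|+|k_2|\ge6$. Those of $\bigwedge^2(\mathfrak g/\mathfrak k)$ satisfy $|k_1|+|k_2|\le4$. By Frobenius reciprocity, $J(\pi)$ has no relative Lie algebra cochains of degree $2$. So $\Pi\to J(\pi)$ is injective on $H^3$.

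The relevant Kostant representative has $w\tilde\rho=(\frac32,-\frac12,\frac12,-\frac32)$ and length $1$. Thus, at level $U_4$, the third cohomology of $J(\pi)$ is the cuspidal $\pi\otimes\pi$ part of the summand $j=1$ in the standard decomposition
$$H^3(e_{\{2\}})=\bigoplus_jH^{3-j}\big(Y_{\{2\}};H^j(\mathfrak n)\big).$$
Restriction to a face is computed by the constant term [Sch]. Hence every nonzero $L^2$ harmonic $3$-form restricts nontrivially to the summand $j=1$.

A class from $\hat Y_4$ restricts into the summand $j=0$. It is cohomologous on $Y_4$ to its harmonic projection, so that projection is zero. Proposition 4.1 gives $H^3(\hat Y_4)=0$. This completes the proof of Proposition 3.3. ∎

## 5. Proof of Theorem C

By a *coalgebra* we mean a sequence $B=(B_n)_{n\ge1}$ of nonnegatively graded $G_n$-modules with coassociative, degree-preserving maps $B_{a+b}\to B_a\boxtimes B_b$. Its cobar complex is
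$$\Omega_n(B)=\bigoplus_{T\subset\{1,\dots,n-1\}}B_{n_1}\boxtimes\dots\boxtimes B_{n_k},\qquad\Omega_0(B)=\mathbb C.$$
An element of internal degree $q$ in a term with $k$ blocks has degree $q+k$. The differential is the alternating sum of the maps that add one element to $T$. Parabolic induction is exact, so the Künneth formula holds for $\boxtimes$.

Restriction to strata makes $C$ a coalgebra. Make $C'$ a coalgebra using restriction on $H^0(Y_n)=H^0(\hat Y_n)$, the coproduct on $\Lambda$, and the zero coproduct on $S_n$. By Lemma 3.2, $f:C'\to C$ is a map of coalgebras.

**Lemma 5.1.** *The complex $\Omega_n(C')$ has no cohomology below degree $n$, and $H^n(\Omega_n(C'))$ is the sum over words in Theorem C.*

*Proof.* By strong approximation, the determinant identifies $\pi_0(Y_n)$ with $\mathrm{Cl}_{\mathfrak N}$. So $C'$ is the direct sum of the coalgebra $S$ and the coalgebras $C^\chi$, where $C^\chi_n=(\chi\circ\det)\otimes\Lambda$.

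Group the factors in each term of $\Omega_n(C')$ into single $S$-factors and maximal runs with the same $\chi$. This writes $\Omega_n(C')$ as a direct sum of $\boxtimes$-products of complexes $\Omega_a(C^\chi)$ and modules $S_a$, with no two adjacent factors having the same $\chi$. Here $S_a$ lies in degree $a$. It therefore suffices to show that $\Omega_a(C^\chi)$ has no cohomology below degree $a$, and has $(\chi\circ\det)\otimes\mathrm{St}_a(R)$ in degree $a$.

Apart from the twist by $\chi\circ\det$, the $T$-term of $\Omega_a(C^\chi)$ is
$$\mathrm{Fun}(P_T(R)\backslash G_a)\otimes\textstyle\bigwedge(W\otimes E_T),$$
where $E_T\subset\mathbb C^a$ is the space of vectors that are constant on blocks. The coproducts on $\Lambda$ correspond to the inclusions among the $E_T$.

The vectors $(1^j,0^{a-j})$, for $j\in T\cup\{a\}$, form a basis of $E_T$. Hence, compatibly with these inclusions,
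$$\textstyle\bigwedge(W\otimes E_T)=\displaystyle\bigoplus_{T'\subset T}\Lambda\otimes(\Lambda^{>0})^{\otimes T'}.$$
So $\Omega_a(C^\chi)$ is the sum over $T'$ of the graded space $\Lambda\otimes(\Lambda^{>0})^{\otimes T'}$ tensored with the complex
$$\bigoplus_{T\supset T'}\mathrm{Fun}(P_T(R)\backslash G_a).$$

This last complex is the $\boxtimes$-product, over the blocks of $T'$, of shifted augmented cochain complexes of Tits complexes over $R$. For a finite ring $R$, the Tits complex of $R^b$ has dimension $b-2$ and is $(b-3)$-connected [Sc1, Theorem A]. So the cohomology is concentrated in the term with $a$ blocks.

The total degree is therefore at least $a$. Equality requires internal degree $0$, hence $T'=\emptyset$, and this gives $\mathrm{St}_a(R)$. ∎

**Lemma 5.2.** *The cone of $\Omega_n(C')\to\Omega_n(C)$ has no cohomology in degrees $\le n$.*

*Proof.* We use induction on $n$. By Lemma 5.1 and the inductive hypothesis, $\Omega_i(C)$ has no cohomology below degree $i$ for $i<n$.

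For $0\le j\le n$, define $\Omega^{(j)}$ like $\Omega_n$, using $C$ on blocks with right endpoint $\le j$ and $C'$ on the other blocks. When a block is cut, apply the coproduct, and then apply $f$ where needed. Since $f$ is a coalgebra map, this is a complex, and there are chain maps
$$\Omega_n(C')=\Omega^{(0)}\to\Omega^{(1)}\to\dots\to\Omega^{(n)}=\Omega_n(C).$$

The terms having a block that ends at $j$ form a subcomplex. On the quotients by these subcomplexes, $\Omega^{(j-1)}\to\Omega^{(j)}$ is the identity. Filter the subcomplexes by the length $a$ of the block ending at $j$. The graded pieces of the cone are
$$\Omega_{j-a}(C)\boxtimes\mathrm{Cone}(f_a)[-1]\boxtimes\Omega_{n-j}(C').$$
By Proposition 3.3, the middle factor has cohomology only in degrees $\ge a+1$. So the product has cohomology only in degrees at least
$$(j-a)+(a+1)+(n-j)=n+1.$$
This holds for each map in the chain, and hence for the composite. ∎

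*Proof of Theorem C.* Form the double complex $\mathcal D=\bigoplus_T\mathcal E(\hat Y_T)$, placing $q$-forms on $\hat Y_T$ in degree $q+|T|+1$. The closed sets $\hat Y_{\{j\}}$ cover $\hat Y_n\setminus Y_n$, and their intersections are the $\hat Y_T$. By Mayer–Vietoris and Lemma 3.1,
$$H^i(\mathcal D)=H^{i-1}_c(Y_n).$$

External products of our chosen closed forms define a $G_n$-equivariant map of double complexes $\Omega_n(C')\to\mathcal D$. It commutes with restriction by Lemma 3.2 and because the representatives of the $S_a$ have compact support.

Take de Rham cohomology first in the cone of this map. The resulting page of the spectral sequence is the cone in Lemma 5.2. So the cone of $\Omega_n(C')\to\mathcal D$ has no cohomology in degrees $\le n$, and
$$H^n(\Omega_n(C'))\cong H^n(\mathcal D)=M_n.$$
Lemma 5.1 now gives the decomposition into words.

To prove (2), let $C^0$ be the coalgebra $(H^0(Y_n))_n$. Put $D_n=H^n(\Omega_n(C^0))$ and $D=\sum_{n\ge0} D_nt^n$. The complex $\Omega_n(C^0)$ has cohomology only in degree $n$, so Euler characteristics give
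$$D=\Big(1+\sum_{n\ge1}(-1)^nH^0(Y_n)t^n\Big)^{-1}.$$
Put $S=S_2t^2+S_3t^3$. Cutting the terms of $\Omega_n(C')$ only at their $S$-factors gives
$$1+\sum_{n\ge1}M_nt^n=\sum_{k\ge0}D(SD)^k=(D^{-1}-S)^{-1}.\qquad∎$$

The ideal class of the determinant defines a $G_n$-invariant, locally constant map $\hat Y_n\to\mathrm{Cl}$. On $\hat Y_T$ it is the product of the classes of the blocks. All maps used to derive (2) respect this grading. So **(2) also holds for $\mathrm{Cl}$-graded representations.**

## 6. Proofs of Theorem B and Corollary D

We use Chevalley's theorem [Ch]: every finite-index subgroup of $\mathcal O^\times$ contains all units congruent to $1$ modulo some nonzero ideal.

*Proof of Theorem B.* Scalars act trivially on $\mathrm{St}_n$, and $\mathcal O^\times/(\mathcal O^\times)^n$ is finite. Hence
$$b_n(c)=\sum_\psi m_n^\psi(c),\qquad m_n^\psi(c)=\dim\mathrm{Hom}_{\mathrm{GL}(\mathcal O_c^n)}(\mathrm{St}_n,\psi\circ\det),$$
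where $\psi$ runs over the finite-order characters of $\mathcal O^\times$.

Fix $\psi$. Choose $\mathfrak N$ so that $\psi^{-1}$ is the pullback of a character $\tilde\psi$ of $R^\times$. Apply to (2) the functor that takes a $G_n$-module to its $(\tilde\psi\circ\det)$-eigenspace. It has three properties.

- By Frobenius reciprocity, it takes $\boxtimes$ to $\otimes$.
- By (1) and Shapiro's lemma, it takes $M_n$ to a space of graded dimension $m_n^\psi=\sum_cm_n^\psi(c)[c]$.
- By the exact sequence $\mathcal O^\times\to R^\times\to\mathrm{Cl}_{\mathfrak N}\to\mathrm{Cl}\to1$, it takes $H^0(Y_n)$ to a space of graded dimension $\delta_\psi e$. Here $e=\sum_c[c]$, and $\delta_\psi$ is $1$ for trivial $\psi$ and $0$ otherwise.

For $K\ne\mathbb Q$ we have $S_3=0$, and so
$$1+\sum_{n\ge1}m_n^\psi t^n=\Big(1-\delta_\psi\frac{et}{1+t}-s_\psi t^2\Big)^{-1},\tag{11}$$
where $s_\psi$ is the graded dimension of the eigenspace in $S_2$.

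If $r\ge2$, then $s_\psi=0$, and only $\psi=1$ contributes. Since $e^2=he$, the right side of (11) is then $1+et/(1-(h-1)t)$. This proves part (1).

If $\mathcal O^\times=\{\pm1\}$ and $K$ is imaginary quadratic, there are two characters $\psi$. Since $\mathrm{GL}_2(\mathbb C)$ is connected, Borel–Serre duality for $\mathrm{GL}(\mathcal O^2_c)$ has no orientation twist. So $m_2^1(c)=g(c)$. Comparing coefficients of $t^2$ in (11) identifies the two elements $s_\psi$ with $s_+$ and $s_-$. This proves part (2).

For the exceptional fields, $b_2=0,1,2,6$ respectively [Ra], and $g=0$ [MPWY, §5.1]. (For $d=-19$, $g=0$ follows from $b_2=0$.) The series in part (2) is then $1+t+(1-st^2)^{-1}$. This proves part (3). ∎

*Proof of Corollary D.* Let $\Gamma\subset\mathrm{SL}_n(\mathcal O)$ contain $\mathrm{SL}_n(\mathcal O,\mathfrak N_0)$. Choose $\mathfrak N\subset\mathfrak N_0$ so that every unit congruent to $1$ modulo $\mathfrak N$ is the $n$th power of a unit congruent to $1$ modulo $\mathfrak N_0$. Then $\mathrm{GL}_n(\mathcal O,\mathfrak N)\subset\mathcal O^\times\Gamma$. By (1), the dual of $H^\nu(\Gamma)$ is the space of $\Gamma$-invariants in the summand of $M_n$ belonging to the identity component.

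If $r\ge2$, the proof of Theorem C gives $M_n\cong D_n$, equivariantly and component by component. Moreover,
$$\pi_0(Y_T)=P_T(K)\backslash\mathrm{GL}_n(\mathbb A_f)/U_n.$$
So $\Omega_n(C^0)$ is, up to a shift by $2$, the sum of the augmented cochain complexes of the quotients $\Gamma_g\backslash\mathcal T_n(K)$. Taking $\Gamma$-invariants on the identity component proves part (1).

For $K=\mathbb Q$ and $\mathfrak N=(m)$, the space $Y_n$ consists of $\kappa$ copies of $\Gamma_n(m)\backslash X_n$. Taking dimensions in (2) proves part (2). ∎

**Remark.** The preprint [Sc2, Theorem A] states that, apart from small $n$ when $r=1$, the Steinberg representation of $\mathrm{SL}_n(\mathcal O/\mathfrak p)$ occurs exactly once in the top cohomology at level $\mathfrak p$. Theorem C gives a larger multiplicity when $h>1$, or when $S_2$ or $S_3$ supplies further copies. The first discrepancy can be checked directly. For $n=2$, the set of cusps of level $\mathfrak p$ maps equivariantly onto $\mathrm{Cl}\times\mathbb P^1(\mathcal O/\mathfrak p)$, so the multiplicity is at least $h$. We do not use [Sc2].
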